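# Soliton resolution and asymptotic stability of $N$-solitons for the Degasperis–Procesi equation with finite-energy data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Degasperis–Procesi equation
$$u_t-u_{txx}+3\kappa u_x+4uu_x=3u_xu_{xx}+uu_{xxx},\qquad \kappa>0,$$
for arbitrary data $u_0\in L^2(\mathbb R)$ with $\kappa+u_0-u_0''\ge0$. We prove that, uniformly on the whole line, the solution splits into one soliton for each eigenvalue of the Lax operator and a remainder that tends to zero. No weighted decay, smallness or genericity is assumed, and there may be infinitely many solitons. In the solitonic region the remainder also vanishes in $L^2$, which gives asymptotic stability of $N$-solitons in the energy space. For Schwartz data the error in that region is $O(t^{-k})$ for every $k$.

**Keywords:** Degasperis–Procesi equation, soliton resolution, asymptotic stability, Weyl functions, reflectionless potentials.

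## 1. Introduction

This paper treats the long-time behaviour of the Cauchy problem for the Degasperis–Procesi (DP) equation
$$u_t-u_{txx}+3\kappa u_x+4uu_x=3u_xu_{xx}+uu_{xxx},\qquad u(x,0)=u_0(x),\tag{1.1}$$
with $\kappa>0$. The equation was singled out by an integrability test in [1], its Lax pair was found in [2], and it models shallow water waves of moderate amplitude [3]. By scaling we take $\kappa=1$, and we write (1.1) as
$$u_t+uu_x+P_x=0,\qquad P=(1-\partial_x^2)^{-1}\big(\tfrac32u^2+3u\big).\tag{1.2}$$
Two features make it harder than the related Camassa–Holm equation. Its spectral problem is of third order, and its conserved energy controls only the $L^2$ norm.

Matsuno [4] constructed the $N$-solitons. Inverse scattering and the Riemann–Hilbert method were developed in [5, 6, 7]. The work closest to ours is that of Zhou, Wang and Fan [8], for generic Schwartz data. With $\xi=x/t$, they obtained soliton resolution with error $O(t^{-1+\rho})$ for $\xi>3$ and $\xi<-\frac38$, and oscillations of size $t^{-1/2}$ in between. The transition zones were studied in [9].

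Less is known in the energy space. Li, Liu and Wu [10] proved orbital stability of a soliton. Deng, Johnson and Lafortune [11] proved linear asymptotic stability and left the nonlinear problem open. Nonlinear asymptotic stability is known for DP peakons, where $\kappa=0$ [12], and for Camassa–Holm solitons and multi-solitons [13].

In this work we take arbitrary data in
$$X=\{u\in L^2(\mathbb R;\mathbb R):\ m:=1+u-u''\ge0\text{ as a distribution}\}.$$
The sign condition is the standard one that excludes wave breaking [10, 14]. The inverse scattering theory uses it in the strict form $m>0$. We distinguish two regions.

- **I. Solitonic region:** $\Omega_\varepsilon(t)=\{x\ge(3+\varepsilon)t\}\cup\{x\le-(\frac38+\varepsilon)t\}$.
- **II. The rest of the line,** including both transition zones.

### 1.1 Main results

For $c>3$ the soliton $\phi_c(x-ct)$ has the even positive profile determined by
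$$(c-\phi_c)^2\phi_c'^2=\phi_c^2\big((c-1-\phi_c)^2-c-1\big).\tag{1.3}$$
Its height $\alpha(c)=c-1-\sqrt{c+1}$ increases from $\alpha(3)=0$. Put $\nu=\sqrt{1+1/c}$. We call $c>3$ a *soliton speed* of $u_0$ if
$$\psi'''-\psi'=\tfrac{\nu}{c}\,(1+u_0-u_0'')\,\psi$$
has a nonzero solution with $e^{\nu x/2}\psi$ bounded.

**Theorem 1.1.** *Let $u_0\in X$, and let $u$ be the global solution of (1.2). The soliton speeds of $u_0$ form a sequence $c_1>c_2>\cdots$ of length $N\in\{0,1,\dots,\infty\}$. If $N=\infty$, then $c_j\to3$. If $N<\infty$, set $c_{N+1}=3$. There are $C^1$ functions $x_j(t)$ with $x_j'(t)\to c_j$ such that, for every finite $J\le N$, the sum $S_J=\sum_{j\le J}\phi_{c_j}(x-x_j(t))$ has the following properties.*

- ***On the whole line,***
$$\lim_{t\to\infty}\|u(t)-S_J(t)\|_{L^\infty(\mathbb R)}=\alpha(c_{J+1}).\tag{1.4}$$
*The right side is zero for $J=N<\infty$, and tends to zero as $J\to\infty$ if $N=\infty$.*
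- ***In the solitonic region,*** *if $c_{J+1}<3+\varepsilon$, then*
$$\lim_{t\to\infty}\|u(t)-S_J(t)\|_{L^2(\Omega_\varepsilon(t))}=0.\tag{1.5}$$

**Corollary 1.2.** *Let $u_*\in X$ have exactly $N<\infty$ soliton speeds $c_j^*$; for instance, let $u_*$ be a smooth $N$-soliton. For each $\varepsilon>0$ there is $\delta>0$ with the following property. If $u_0\in X$ and $\|u_0-u_*\|_{L^2}<\delta$, then $|c_j-c_j^*|<\varepsilon$ for $j\le N$, and $c_{N+1}<3+\varepsilon$. In particular $u(t)-S_N(t)\to0$ in $L^2(\Omega_\varepsilon(t))$.*

**Theorem 1.3.** *Let $u_0\in X\cap\mathcal S(\mathbb R)$. There are constants $b_j$ such that, whenever $c_{J+1}<3+\varepsilon$,*
$$\sup_{x\in\Omega_\varepsilon(t)}\Big|u(x,t)-\sum_{j\le J}\phi_{c_j}(x-c_jt-b_j)\Big|=O(t^{-k})\quad\text{for every }k.$$

Theorem 1.1 removes the smoothness, decay and genericity assumptions of [8] and covers all $x$ at once. Theorem 1.3 improves the error $O(t^{-1+\rho})$ of [8]. In region II we prove decay without a rate, so the oscillatory formulas of [8, 9] remain more precise there for their data.

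The main step is to show that every long-time local limit of $u$ is reflectionless. For spatial shifts of Jacobi and Schrödinger operators, such a statement is a theorem of Remling [16], based on work of Breimesser and Pearson [15]. Their argument uses a positivity that the time flow lacks. We recover this positivity locally in the spectral parameter, along space-time paths on which $u$ is small outside a bounded number of short segments.

Several other ideas are borrowed. Lemma 4.3 is a local sum rule in the spirit of [17, 18]. Lemma 2.3 is a form of the total positivity used in [19]. The weighted energy estimates follow Martel and Merle [20]. Removing a soliton in order to prove its stability goes back to Merle and Vega [21]. Bäcklund transformations for DP appear in [22, 23].

### 1.2 Organization of the paper

Section 2 develops the spectral theory on $X$. Section 3 counts and locates the eigenvalues. Section 4 proves that long-time limits are reflectionless, and Section 5 identifies them. Theorem 1.1 and Corollary 1.2 are proved in Section 6, and Theorem 1.3 in Section 7.

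## 2. The Lax pair and its spectral analysis

### 2.1 The flow on $X$

Give $X_K=\{u\in X:\|u\|_{L^2}\le K\}$ the topology of locally uniform convergence. Write $v=(4-\partial_x^2)^{-1}u$.

**Lemma 2.1.** *(a) Each $u\in X_K$ satisfies $|u'|\le1+u\le e(1+K)$. Hence $u\in C_0(\mathbb R)$, and $X_K$ is compact.*

*(b) For $u_0\in X$, equation (1.2) has a unique solution in $L^\infty_{\rm loc}(\mathbb R;L^2\cap W^{1,\infty})$. It stays in $X_K$ with $K=2\|u_0\|_{L^2}$ and is Lipschitz on $\mathbb R^2$. It is the limit in $C_{\rm loc}(\mathbb R;L^2\cap L^\infty)$ of the solutions with mollified data.*

*Proof.* Part (a) follows from $1+u=\frac12e^{-|x|}*m$ and the Arzelà–Ascoli theorem.

For $u_0\in X\cap H^\infty$ there is a global $H^\infty$ solution that stays in $X$ and conserves $\mathcal E=\int u(u-3v)$; see [10, §2]. Here $\frac14\|u\|_{L^2}^2\le\mathcal E\le\|u\|_{L^2}^2$. Negative times are covered by the symmetry $u\mapsto u(-x,-t)$. The difference $d$ of two solutions with mean $\bar u$ solves
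$$d_t+(\bar ud)_x+3\partial_x(1-\partial_x^2)^{-1}(\bar ud+d)=0.$$
So $|\frac{d}{dt}\|d\|_{L^2}^2|\le C\|d\|_{L^2}^2$, with $C$ controlled by the Lipschitz norms. Together with (a), this proves (b). ∎

For $Q=(x,t)$ write $u^Q=u(x+\cdot,t)$. Let the *hull* $\mathcal H\subset X_K$ be the closure of the set of all $u^Q$. Call $Q$ *$\delta$-quiet* if $|u^Q|\le\delta$ on $[-1/\delta,1/\delta]$. For small $\delta$, a continuous function on $\mathcal H$ is close to its value at $0$ at all $\delta$-quiet points.

**Lemma 2.2.** *(a) In each strip $i\le t\le i+1$, the points that are not $\delta$-quiet can be covered by $C_\delta$ unit squares.*

*(b) Let $\Theta\in C^1(\mathbb R^2)$ have bounded gradient. Suppose $|\Theta_t+c\Theta_x|(Q)\le G(u^Q)$, where $G$ is continuous on $\mathcal H$ and $G(0)=0$. Then $\Theta(x+ct,t)=\Theta(x,0)+o(t)$ as $t\to\infty$, uniformly in $x$.*

*Proof.* A point that is not quiet lies within $1/\delta$ of a disc of fixed radius on which $|u|>\delta/2$. The $L^2$ bound then gives (a).

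For (b), replace $x$ by $x+h$ with $0\le h\le\gamma t$, at a cost $O(\gamma t)$. Integrate along the lines of speed $c$ and average over $h$. By (a), the result is at most $t\sup_{\rm quiet}G+C_\delta/\gamma$. Let $t\to\infty$, and then $\delta,\gamma\to0$. ∎

### 2.2 The Lax pair

The Lax pair of [2] is
$$\psi_{xxx}-\psi_x=zm\psi,\qquad \psi_t=z^{-1}\psi_{xx}-u\psi_x+u_x\psi.\tag{2.1}$$
Put $s=zu$, and introduce the quasi-derivatives
$$y_0=\psi,\qquad y_1=\psi_x+s\psi,\qquad y_2=\psi_{xx}+s_x\psi-s\psi_x-\tfrac12s^2\psi.$$
Then (2.1) becomes $y_x=Ay$, $y_t=By$, where
$$A=\begin{pmatrix}-s&1&0\\-\frac32s^2&2s&1\\ z+s^3&1-\frac32s^2&-s\end{pmatrix},\quad zB=\begin{pmatrix}\frac12s^2&0&1\\ z+s^3-z^2P_x&1-s^2&0\\ -\frac34s^4-z^2P&z+s^3+z^2P_x&1+\frac12s^2\end{pmatrix}.$$
No derivative of $u$ appears. So $A(Q)$ and $B(Q)$ are continuous functions of $u^Q\in X_K$. By Lemma 2.1(b), the two equations have a joint fundamental matrix for every $u_0\in X$.

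If $y$ and $\eta$ solve the $x$-equation at $z$ and $-z$, with first components $\psi$ and $\tilde\psi$, then
$$\langle y,\eta\rangle=y_2\eta_0-y_1\eta_1+y_0\eta_2-y_0\eta_0=\psi''\tilde\psi-\psi'\tilde\psi'+\psi\tilde\psi''-\psi\tilde\psi$$
is independent of $x$. The reflection $\check u(x)=u(-x)$ acts by $z\mapsto-z$ and $y\mapsto(y_0,-y_1,y_2)(-x)$. It preserves this pairing.

Let $z_*=2/(3\sqrt3)$. Order the roots of $\lambda^3-\lambda=z$ so that $\operatorname{Re}\lambda_1\le\operatorname{Re}\lambda_2\le\operatorname{Re}\lambda_3$. The first inequality is strict off $[z_*,\infty)$, and the second is strict off $(-\infty,-z_*]$. Also $\lambda_j(-z)=-\lambda_{4-j}(z)$. For $u=0$, the vectors $\mathbf e_j=(1,\lambda_j,\lambda_j^2)$ are eigenvectors of $A$ and $B$, with eigenvalues $\lambda_j$ and $\lambda_j^{-1}+z^{-1}$.

We use the following standard facts on asymptotically constant systems and exponential dichotomies [24].

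1. Every nonzero solution has *exponents* $\lim_{x\to\pm\infty}x^{-1}\log|y|$ among the $\operatorname{Re}\lambda_j$. At each end some basis realizes all three. If the exponent belongs to a single root $\lambda_j$, then the direction $[y]$ tends to $[\mathbf e_j]$.
2. For $z\notin[z_*,\infty)$ there is a solution $y^+$, unique up to a factor, with exponent $\operatorname{Re}\lambda_1$ at $+\infty$. For $z\notin(-\infty,-z_*]$ there is likewise $y^-$ with exponent $\operatorname{Re}\lambda_3$ at $-\infty$. These lines are holomorphic in $z$ and continuous in $u\in C_0$. Their convergence at infinity is locally uniform in $z$.
3. For small $|z|$ there are three solutions whose directions stay near $[\mathbf e_1],[\mathbf e_2],[\mathbf e_3]$ on the whole line. They are holomorphic in $z$ in the sup norm. The first and third are $y^+$ and $y^-$.
4. Suppose $d'=G(x)d+O(|d|^2)+h$ on an interval $I$, the linear part has an exponential dichotomy on $\mathbb R$, and $\sup_I|d|$ is small. Then, for some $\gamma>0$,
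$$|d(x)|\le C\int_Ie^{-\gamma|x-x'|}|h(x')|\,dx'+Ce^{-\gamma\operatorname{dist}(x,\partial I)}.\tag{2.2}$$

We apply (2.2) to the equation for $[y]$. Its linearization at $[\mathbf e_j]$ has the eigenvalues $\lambda_i-\lambda_j$, $i\ne j$.

For $z\notin[z_*,\infty)$ define
$$D(z)=\langle y^+(z),y^-(-z)\rangle,\qquad \Pi(x,z)=\frac{y^+(x,z)\,\langle\,\cdot\,,y^-(x,-z)\rangle}{D(z)},\qquad g=\Pi_{02}.$$
Let $\sigma(u)$ be the zero set of $D$. Its points are the *eigenvalues*. One checks that $D(0)\ne0$ and $\sigma(\check u)=\sigma(u)$.

Evaluating the pairing at $-\infty$ shows that $z\in\sigma(u)$ exactly when the exponent of $y^+$ at $-\infty$ is not $\operatorname{Re}\lambda_1$. Since $B$ is bounded, the time flow preserves exponents. So it preserves $[y^\pm]$ and $\sigma(u)$.

The map
$$c(E)=\frac1{\lambda_1\lambda_2}=\frac{1}{\lambda_3^2-1}$$
is a decreasing bijection of $(0,z_*)$ onto $(3,\infty)$. It identifies the eigenvalues in $(0,z_*)$ with the soliton speeds, since $\nu=\lambda_3=-\lambda_1-\lambda_2$ and $E=\nu/c$.

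### 2.3 Positivity and its consequences

For $0\le\theta<\pi$ define
$$\mathcal C_\theta=\{(r_je^{i\varphi_j})_{j=0}^2:\ r_j\ge0,\ \varphi_0\le\varphi_1\le\varphi_2\le\varphi_0+\theta\}.$$
Let $\mathcal C_{-\theta}$ be its complex conjugate. At a jump of $u'$ we use the mean of the one-sided limits.

**Lemma 2.3.** *Let $\zeta=-z=|\zeta|e^{i\theta}$ with $|\theta|<\pi$. Put $\psi=y_0^-(\cdot,\zeta)$ and $\tilde\psi=y^+_0(\cdot,z)$. For every $x$, the vectors*
$$p=(\psi,\ \psi'+\psi,\ \psi''+\psi'),\qquad q=(\tilde\psi,\ -\tilde\psi'-\tilde\psi,\ \tilde\psi''+\tilde\psi')$$
*lie in $\mathcal C_\theta$, and*
$$|D(z)|\ge\cos(\theta/2)\,|p_2q_0|.\tag{2.3}$$

*Proof.* By conjugation, continuity and mollification, we may assume $\theta>0$ and $u\in H^\infty$. We have
$$p_0'=-p_0+p_1,\qquad p_1'=p_2,\qquad p_2'=p_2+\zeta mp_0.$$
The forward flow is a limit of products of positive diagonal matrices and of the operations
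$$p_0\mapsto p_0+ap_1,\qquad p_1\mapsto p_1+ap_2,\qquad p_2\mapsto p_2+a\zeta p_0\qquad(a\ge0).$$
Each of these preserves $\mathcal C_\theta$.

As $x\to-\infty$, $[p]$ tends to $[(1,\lambda+1,\lambda(\lambda+1))]$ with $\lambda=\lambda_3(\zeta)$. The arguments of $\lambda-1$, $\lambda$ and $\lambda+1$ are positive and add up to $\theta$. So this limit lies in the interior of the cone, and $p(x)\in\mathcal C_\theta$ for all $x$. The same argument applies to $q$ in the backward direction, with limit $(1,\lambda-1,\lambda(\lambda-1))$.

Finally, $D=p_2q_0+p_1q_1+p_0q_2$. The arguments of these three terms differ pairwise by at most $\theta$, which gives (2.3). ∎

We shall use an elementary bound. Let $h$ be holomorphic for $|z-E|\le r$, with $E$ real, and let $|h|\le M|\operatorname{Im}z|^{-k}$. The maximum principle, applied to $((z-E)^2-r^2)^kh$, gives
$$|h|\le C_kMr^{-k}\quad\text{for }|z-E|\le r/2.\tag{2.4}$$

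**Proposition 2.4.** *Let $u\in X_K$.*

*(a) On compact subsets of $\mathbb C\setminus\{0\}$ we have $|\Pi(x,z)|\le C/|\operatorname{Im}z|$, uniformly in $x$ and $u$. All eigenvalues are simple and lie in $(0,z_*)$. They can accumulate only at $z_*$.*

*(b) $y_0^+(x,z)\ne0$ for $z\notin[0,\infty)$. For fixed $x$ and $|z|\ge1$, we have $|g|\le C|z|^2/|\operatorname{Im}z|^2$.*

*(c) If $u_n\to u$ in $X_K$, then $\Pi_n\to\Pi$ locally uniformly for $z\notin[0,\infty)$. Suppose also that all $\sigma(u_n)$ lie in a set $\sigma$ with no accumulation point in $(0,z_*)$. Then $\sigma(u)\subset\sigma$, the convergence holds near each point of $(0,z_*)\setminus\sigma$, and the residues at points of $\sigma$ converge.*

*Proof.* (a) By translation take $x=0$, and normalize both solutions to have length one there. By (2.3), it suffices to bound $\sup_x|p_2q_0|$ from below, uniformly.

If no such bound exists, compactness gives $u\in X_K$ and nonzero solutions at some $\pm\zeta\ne0$ with $p_1'q_0=0$ almost everywhere. The form of $A$ shows that the zeros of $q_0$ are isolated. Thus $p_2=p_1'=0$, so $p_0=a+be^{-x}$ and $mp_0=0$. Then $m$ is supported in at most one point. This is impossible, because $1+u\to1$ at infinity.

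Hence $D\ne0$ off $[0,\infty)$ and the bound on $\Pi$ holds. That bound excludes multiple poles.

(b) For $z<0$, the cone condition makes $|e^xq_0|$ nonincreasing, and $q_0\ne0$ near $+\infty$. Off the real axis, $q_1/q_0$ and $q_2/q_0$ are meromorphic in each half-plane, and their imaginary parts have a fixed sign. So they have no poles, and $q_0\ne0$.

Likewise $\zeta p_0/p_2$ maps the upper half-plane into its closure. It is therefore $O(|\zeta|^2/|\operatorname{Im}\zeta|)$ for $|\zeta|\ge1$. Now use $|g|\le|p_0/p_2|/\cos(\theta/2)$ and $2\cos(\theta/2)\ge|\sin\theta|$.

(c) Let $0<\theta<\pi$. Any limit of $[y_n^-(\zeta)]$ is a solution for $u$ with $\arg(p_1/p_0)\in[0,\theta]$. As $x\to-\infty$, $p_1/p_0$ tends to some $1+\lambda_j(\zeta)$. Since $\operatorname{Im}\lambda_2<0$ and $\arg(1+\lambda_1)\in(\theta,\pi)$, we must have $j=3$. So the limit is $[y^-]$.

Reflection and conjugation now give $\Pi_n\to\Pi$ for nonreal $z$. The remaining claims follow from (a), (2.4) and Vitali's theorem, applied to $\Pi_n$ or to $(z-E)\Pi_n$. ∎

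### 2.4 Reduction to a Riccati equation

Let $\operatorname{Re}z>0$, and write $[y^+(x,-z)]=[(1,a_1,a_2)]$. The annihilator of $y^+(-z)$ is the plane
$$\mathcal V=\{y:\ y_2=a_1y_1+(1-a_2)y_0\}.$$
It consists of the solutions with exponent below $\operatorname{Re}\lambda_3$ at $+\infty$, so the time flow preserves it. It does not contain $y^-(z)$, because $D(-z)\ne0$.

In the coordinates $Y=(y_0,y_1)$ on $\mathcal V$, the Lax pair becomes
$$Y_x=\mathcal AY,\qquad Y_t=\mathcal BY.\tag{2.5}$$
By Proposition 2.4, these matrices are jointly continuous in $(u^Q,z)$. They are holomorphic in $z$ and real for real $z$. The *slope* $w=y_1/y_0$ satisfies
$$w_x=-w^2+(3s+a_1)w+1-a_2-\tfrac32s^2.\tag{2.6}$$
For $u=0$ the right side is $-(w-\lambda_1)(w-\lambda_2)$.

Now let also $z\notin[z_*,\infty)$. The solutions $y^+(-z)$ and $y^-(-z)$ have different exponents at $-\infty$, so they are independent. Let $y^0(z)$ span their common annihilator. Then $y^+,y^0\in\mathcal V$, and they are parallel exactly when $z\in\sigma(u)$. Denote their slopes by $w^+$ and $w^0$. Comparing exponents gives
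$$\begin{aligned}&x\to+\infty:&&w^+\to\lambda_1,\ \text{and every other slope tends to }\lambda_2;\\ &x\to-\infty:&&w^0\to\lambda_2,\ \text{and every other slope tends to }\lambda_1.\end{aligned}\tag{2.7}$$
In particular, the time flow preserves $[y^0]$.

**Lemma 2.5.** *The functions $w^+-zu$ for $\operatorname{Im}z>0$, and $w^0-zu$ for $\operatorname{Im}z<0$, take values in the closed upper half-plane of the Riemann sphere.*

*Proof.* Note that $w-zu=\psi'/\psi$. The first claim is contained in Lemma 2.3.

For the second, let $\zeta=-z$ have argument $\theta\in(0,\pi)$. Form $p\in\mathcal C_\theta$ from $y^-(\zeta)$ and $q\in\mathcal C_{\theta-\pi}$ from $y^+(\zeta)$, with $p_0=q_0=1$. Put $r=(\psi,\psi'+\psi,\psi''+\psi')$ for $\psi=y^0_0$. The two annihilation conditions give $r_1(p_1+q_1)=r_0(p_2-q_2)$. Each of the four terms of $(p_2-q_2)\overline{(p_1+q_1)}$ has nonnegative imaginary part. ∎

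## 3. Contribution of the discrete spectrum

**Lemma 3.1.** *For $u\in X$ and $E\in(0,z_*)$, the zeros of $y_0^+(\cdot,E)$ are simple. Their number is $\#\big(\sigma(u)\cap(0,E)\big)$.*

*Proof.* By (2.6), zeros are simple, and at each of them the slope passes from $-\infty$ to $+\infty$ as $x$ increases.

Fix $E_0$, and let $\ell=\frac12(\lambda_1+\lambda_2)(E_0)$. For $E$ near $E_0$ and $|x|\ge R$ with $R$ large, we have $w_x>0$ at $w=\ell$. On these two half-lines, $(\ell,\infty)$ is therefore forward invariant and $(-\infty,\ell)$ is backward invariant. By (2.7), $w^+$ is finite on $[R,\infty)$ and $w^0$ is finite on $(-\infty,-R]$. Choose $R$ so that $w^+(-R,E_0)$ is finite too. The number of zeros in $[-R,R]$ is then constant for $E$ near $E_0$.

On $(-\infty,-R)$, either $w^+\equiv w^0$, or $w^+$ starts below $w^0$ and never meets it. So $w^+$ has one pole there if $w^+(-R)>w^0(-R)$, and none otherwise. By Lemma 2.5, $w^+(-R,E)-w^0(-R,E)$ is nondecreasing near $E_0$. It vanishes exactly at eigenvalues.

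The number of zeros is thus left-continuous and changes only at eigenvalues, where it increases by one. For small $E$ it is zero, by fact 3. ∎

**Proposition 3.2.** *Let $Q_n=(x_n,t_n)$ with $t_n\to\infty$ and $x_n/t_n\to\xi\in[-\infty,\infty]$. Suppose $u^{Q_n}\to\tilde u$. Then every $E\in\sigma(\tilde u)$ belongs to $\sigma(u_0)$ and satisfies $c(E)=\xi$.*

*Proof.* The inclusion follows from Proposition 2.4(c). Let $E\in\sigma(u_0)$ and $c=c(E)\ne\xi$. Let $\mathcal R(Q)$ be the residue at $E$ of $\Pi|_{\mathcal V}$, written as a $2\times2$ matrix. For any potential with eigenvalue $E$ this residue is nonzero, because $y^-(-E)$ does not annihilate $\mathcal V$.

The map $\Pi|_{\mathcal V}$ projects onto $y^+$ along $y^0$. Hence
$$\mathcal R_x=[\mathcal A,\mathcal R],\qquad \mathcal R_t=[\mathcal B,\mathcal R].$$
For $u=0$ the matrix $\mathcal B+c\mathcal A$ is scalar, since $c\lambda_1+\lambda_1^{-1}=c\lambda_2+\lambda_2^{-1}$. So Lemma 2.2(b) applies to $\log|\mathcal R|$.

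The solution $y^+(E)$ has exponents $\lambda_1$ at $+\infty$ and $\lambda_2$ at $-\infty$. By reflection, $y^-(-E)$ has exponents $-\lambda_2$ at $+\infty$ and $-\lambda_1$ at $-\infty$. It follows that
$$\log|\mathcal R(x,t)|\le-(\lambda_2-\lambda_1)|x-ct|+o(|x|+t).$$
Thus $\mathcal R(Q_n)\to0$. By Proposition 2.4(c), $E\notin\sigma(\tilde u)$. ∎

## 4. Contribution of the continuous spectrum

Fix $E_0>z_*$. Below, $\mathbb D$ is a small disc centred at $E_0$, $\mathbb D^\pm$ are its upper and lower halves, and $I=\mathbb D\cap\mathbb R$. We write $h^*(z)=\overline{h(\bar z)}$. On $\mathbb D$ the two nonreal roots are
$$\lambda_\pm=\tfrac12(-\lambda_3\pm i\mu),\qquad \mu=\sqrt{3\lambda_3^2-4},$$
and $\mu'>0$ on $I$. We have $\lambda_1=\lambda_\pm$ on $\mathbb D^\pm$.

### 4.1 Reflectionless potentials

We say that $u\in X$ is *reflectionless at $E_0$* if, on some $\mathbb D$, a holomorphic family $\ell(z)\subset\mathcal V$ of lines of solutions equals $[y^+]$ on $\mathbb D^+$ and $[y^0]$ on $\mathbb D^-$.

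Let $W$ be the slope of $\ell$ at $x$. By Lemma 2.5, $W-zu(x)$ maps all of $\mathbb D$ into the closed upper half-plane. For large $x$ it is not a constant in $\mathbb R\cup\{\infty\}$, by (2.7). Hence $\operatorname{Im}W(E_0)>0$, and $\ell\ne\ell^*$ near $E_0$.

**Lemma 4.1.** *The potential $u$ is reflectionless at $E_0$ in either of the following cases.*

*(a) It is reflectionless at all other points near $E_0$.*

*(b) $\check u$ is reflectionless at $E_0$.*

*Proof.* (a) The function $W-zu(x)$ omits the lower half-plane on a punctured disc. So its singularity is removable.

(b) Reflecting the family for $\check u$ gives holomorphic lines $\eta(z)$ of solutions at $-z$. On $\mathbb D^+$ we have $\eta=[y^-(-z)]$. On $\mathbb D^-$, $\eta$ is the annihilator of $y^+(z)$ and $y^-(z)$. Thus $\eta$ always annihilates $y^-(z)$, whereas $y^+(-z)$ does not.

The common annihilator of $\eta$ and $y^+(-z)$ is therefore a holomorphic line. It equals $[y^0]$ on $\mathbb D^+$ and $[y^+]$ on $\mathbb D^-$. Apply $*$ to it. ∎

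### 4.2 Contraction along quiet segments

Use the coordinate
$$f=e^{i\Lambda z}\,\frac{w-\lambda_+}{w-\lambda_-},$$
where $\Lambda$ is a large constant. Let $f^+$ correspond to $w^+$. On $\mathbb D^+$, Lemma 2.5 and $u\ge-1$ give $\operatorname{Im}w^+\ge-\operatorname{Im}z$. Hence
$$|w^+-\lambda_+|\le|w^+-\lambda_-|+C\operatorname{Im}z,\qquad |w^+-\lambda_-|\ge1/C.$$
We fix $\Lambda$ so large that
$$|f^+|<1\quad\text{on }\mathbb D^+\text{ for all }u\in X_K.\tag{4.1}$$

For real $z$ the system (2.5) is real, so it acts by automorphisms of the disc $|f|<1$. Along a direction $(\dot x,\dot t)$ it therefore takes the form
$$\dot f=\beta-i\vartheta f-\beta^*f^2,\qquad\vartheta=\vartheta^*.\tag{4.2}$$
Here $\beta$ and $\vartheta$ are continuous in $(u^Q,z)$ and holomorphic in $z$. For $u=0$,
$$\beta=0,\qquad\vartheta=\mu\dot x-\omega(\mu)\dot t,\qquad\omega(\mu)=\frac{3\mu}{1+\mu^2}.$$
Let $V=\omega'(\mu(E_0))$ be the group velocity. Call a direction *admissible* if $\dot x-V\dot t>0$. The direction $(1,0)$ is always admissible.

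**Lemma 4.2.** *Fix finitely many admissible directions. For small $\mathbb D$ and $\delta$ there is $c_0>0$ such that $\operatorname{Im}\vartheta/\operatorname{Im}z\ge c_0$ at all $\delta$-quiet points. Along a segment of such points, the flow (4.2) maps $\{|f|\le1\}$ into itself. It does so forward if $\operatorname{Im}z\le0$, and backward if $\operatorname{Im}z\ge0$.*

*Proof.* By Cauchy's estimates we can arrange $\operatorname{Re}\partial_z\vartheta\ge c_0$ and $|\partial_z\beta|\le c_0/4$ on $\mathbb D$ at quiet points. On $|f|=1$,
$$\tfrac12(|f|^2)^{\displaystyle\cdot}=\operatorname{Im}\vartheta+\operatorname{Re}\big((\beta(z)-\beta(\bar z))\bar f\big).$$
This has the sign of $\operatorname{Im}z$. ∎

**Lemma 4.3.** *As $h\to+\infty$, the boundary values $f^+((h,0),E+i0)$ tend to $0$ in $L^2_{\rm loc}(I)$.*

*Proof.* We work on the line $t=0$. Apply (2.2) to $[y^+(-z)]$. It shows that $a_1$ and $a_2$ differ from their limits at $+\infty$ by functions whose $L^2(h,\infty)$ norms tend to zero, uniformly in $z$. By (2.6),
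$$\epsilon_h:=\sup_{z\in\mathbb D}\|\beta(\cdot,z)\|_{L^2(h,\infty)}\to0.$$

For large $h$, all points of $[h,\infty)$ are quiet. Let $f_L$ solve (4.2) on $[h,L]$ with $f_L(L)=0$. By Lemma 4.2, $|f_L|\le1$ for $\operatorname{Im}z\ge0$, and
$$\tfrac12(|f_L|^2)_x\ge c_0\operatorname{Im}z\,|f_L|^2-(|\beta|+|\beta^*|)|f_L|.$$
Integrating gives $\|f_L\|_{L^2(h,L)}\le2\epsilon_h/(c_0\operatorname{Im}z)$. So the holomorphic function $H(z)=\int_h^L\beta^*f_L\,dx$ satisfies $|H|\le C\epsilon_h^2/\operatorname{Im}z$ on $\mathbb D^+$. It is continuous up to $I$.

For real $z$, equation (4.2) gives $\partial_x\log(1-|f_L|^2)=-2\operatorname{Re}(\beta^*f_L)$. Hence
$$|f_L(h,E)|^2\le-\log(1-|f_L(h,E)|^2)=-2\operatorname{Re}H(E).$$
Extend $0\le\varphi\in C_c^\infty(I)$ to $\tilde\varphi\in C_c^\infty(\mathbb D)$ with $|\bar\partial\tilde\varphi|\le C|\operatorname{Im}z|$. Stokes' theorem gives $|\int\varphi H\,dE|\le C_\varphi\epsilon_h^2$. Therefore
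$$\int\varphi\,|f_L(h,E)|^2\,dE\le C_\varphi\epsilon_h^2.$$

As $L\to\infty$, $f_L(h,z)\to f^+(h,z)$ on $\mathbb D^+$. Indeed, $f^+\to0$ at $+\infty$, and $y^+$ dominates the other solutions in the backward direction. The boundary values then converge weakly, so the bound passes to $f^+$. ∎

**Lemma 4.4.** *Let $f_n$ on $\mathbb D^+$ and $\varphi_n$ on $\mathbb D^-$ be holomorphic and bounded by $1$. Suppose the boundary values of $f_n-\varphi_n$ tend to $0$ in measure on $I$. Then along a subsequence $f_n$ and $\varphi_n$ converge to the restrictions of one function $\Phi$ holomorphic on $\mathbb D$. Moreover, $f_n\to\Phi$ in measure on $I$.*

*Proof.* By Montel's theorem we may assume that both sequences converge locally uniformly. Their boundary values then converge weakly. The two limits agree on $I$, so they glue by Morera's theorem.

The products $f_n\varphi_n^*$ are bounded and holomorphic on $\mathbb D^+$, and they converge to $\Phi\Phi^*$. So $\int_If_n\bar\varphi_n\to\int_I|\Phi|^2$. Hence $\|f_n\|_{L^2(I)}\to\|\Phi\|_{L^2(I)}$, and the weak convergence is strong. ∎

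### 4.3 Long-time limits

**Proposition 4.5.** *Let $Q_n=(x_n,t_n)$ with $t_n\to\infty$, and suppose $u^{Q_n}\to\tilde u$. Then $\tilde u$ is reflectionless at every $E_0>z_*$.*

*Proof.* We pass to subsequences freely. Assume $x_n/t_n\to\xi\in[-\infty,\infty]$. The equation $\omega'(\mu)=\xi$ has at most two positive roots. By Lemma 4.1(a), we may assume $V\ne\xi$.

If $\xi<V$, replace $u$ by $u(-x,-t)$ and $Q_n$ by $-Q_n$, and use Lemma 4.1(b). So we may assume that the $t_n$ have a fixed sign, that $|t_n|\to\infty$, and that
$$x_n-Vt_n\ge3\epsilon|t_n|\quad\text{for some }\epsilon>0.$$

*Step 1: the path.* For $h\in[\frac\epsilon2|t_n|,\epsilon|t_n|]$, consider the following path. It runs straight from $(h,0)$ to $(h+Vt_n+\epsilon|t_n|,t_n)$, and then horizontally to $Q_n$. Both directions are admissible and independent of $n$. The horizontal leg has length at least $\epsilon|t_n|$. Fix $\delta$ as in Lemma 4.2.

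By Lemma 2.2(a), the points between times $0$ and $t_n$ that are not quiet lie in $O(|t_n|)$ unit squares. Each square meets the first leg only for a set of $h$ of bounded measure. So for some $h=h_n$, the first leg meets $O(1)$ squares. The horizontal leg also meets $O(1)$ squares.

The path thus consists of a fixed number of segments, each of which is quiet or of bounded length. We may also assume that there are $R_0$ and $R_n\to\infty$ such that $[x_n-R_n,x_n-R_0]\times\{t_n\}$ is one of the quiet segments.

*Step 2: propagation.* Call a sequence of points $Z_n$ *regular* if
$$f^+(Z_n,E+i0)\to\Phi(E)\quad\text{in measure on }I,$$
for some disc $\mathbb D$ and some $\Phi$ holomorphic on $\mathbb D$ with $\sup|\Phi|<1$. By Lemma 4.3, the starting points $(h_n,0)$ are regular.

Let $Z_n$ be regular, and let $Z_n'$ be the other end of the next segment. Let $T_n(z)$ be the Möbius map given by (4.2) along that segment. Then $f^+(Z_n')=T_nf^+(Z_n)$. We show that $Z_n'$ is regular.

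Suppose the segments have bounded length. Then $T_n\to T$ locally uniformly in $z$, and $f^+(Z_n')\to T\Phi$ in measure on $I$. Since $|T\Phi(E_0)|<1$, it suffices to shrink $\mathbb D$.

Suppose the segments are quiet. By Lemma 4.2, $\varphi_n=T_n\Phi$ is holomorphic and bounded by $1$ on $\mathbb D^-$. For real $E$, the map $T_n(E)$ preserves the pseudo-hyperbolic distance. So on $I$,
$$|f^+(Z_n')-\varphi_n|\le\frac{2\,|f^+(Z_n)-\Phi|}{1-\sup|\Phi|}\to0\quad\text{in measure}.$$
Lemma 4.4 gives a holomorphic limit $\Phi'$ on $\mathbb D$ with $|\Phi'|\le1$. On $\mathbb D^+$ it is the function $f^+$ of a limit of $u^{Z_n'}$, by Proposition 2.4(c). By (4.1) and the maximum principle, $|\Phi'|<1$ on $\mathbb D$. We shrink $\mathbb D$ again.

*Step 3: identification.* After finitely many steps, we apply the quiet case to $[x_n-R_n,x_n-R_0]\times\{t_n\}$. On $\mathbb D^+$, the resulting $\Phi'$ is the function $f^+$ of $\tilde u$ at $x=-R_0$.

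Let $z\in\mathbb D^-$. Then $\varphi_n(z)$ is the endpoint of a solution of (4.2) that is bounded by $1$ on the whole segment. Hence the solution of the Riccati equation of $\tilde u$ with value $\Phi'(z)$ at $-R_0$ satisfies $|f|\le1$ on $(-\infty,-R_0]$.

On $\mathbb D^-$ the slope $\lambda_1=\lambda_-$ corresponds to $f=\infty$. So this solution does not tend to $\lambda_1$ at $-\infty$. By (2.7), it is $w^0$. Thus $\Phi'$ defines the required family of lines. ∎

## 5. Identification of the reflectionless limits

**Proposition 5.1.** *Let $u\in X$ be reflectionless at every $E_0>z_*$. If $\sigma(u)=\varnothing$, then $u=0$. If $\sigma(u)=\{E\}$, then $u$ is a translate of $\phi_{c(E)}$.*

*Proof.* Let $c=c(E)$ in the second case, and let $c\in\mathbb R$ be arbitrary in the first. Fix $x$, put $k_j=c\lambda_j+\lambda_j^{-1}$, and define
$$F(z)=(k_1-k_2)\,g(x,z)+(k_3-k_2)\,g(x,-z).$$
This function is odd.

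*Step 1: $F=1/z$.* The factor $k_1-k_2$ vanishes at $E$. It cancels the simple pole of $g$ there.

For nonreal $z$ with $\operatorname{Re}z>0$, the matrix $\Pi$ projects onto $y^+$ along $y^0$ and $y^-$. The projection onto $y^-$ along $\mathcal V$ has $(0,2)$ entry $g(x,-z)$. So $F$ is the $(0,2)$ entry of the matrix with eigenvalues $k_1,k_2,k_3$ on $y^+,y^0,y^-$.

Near any $E_0>z_*$, and in both half-discs, this matrix acts on $\ell$ and $\ell^*$ by $c\lambda_++\lambda_+^{-1}$ and $c\lambda_-+\lambda_-^{-1}$ respectively. It is therefore holomorphic near $E_0$. Hence $F$ is holomorphic on $\mathbb C\setminus\{0,\pm z_*\}$.

Near $z_*$, Proposition 2.4(a) gives $|F|\le C|z-z_*|^{1/2}/|\operatorname{Im}z|$. By (2.4), $F=O(|z-z_*|^{-1/2})$. So $\pm z_*$ are removable singularities.

At infinity, Proposition 2.4(b) and (2.4) give $F=O(|z|^{1/3})$. At zero, $g(x,0)=\frac12$ and $zk_2\to-1$, so $zF\to1$. Thus $F-1/z$ is entire, odd and $O(|z|^{1/3})$. It vanishes identically.

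*Step 2: expansion of $g$.* For every $u\in X$ we claim that
$$g(x,z)=\tfrac12+\big(3v+\tfrac34\big)z+\big(P+\tfrac32\big)z^2+O(z^3).\tag{5.1}$$
Let $M_j=\psi_j'/\psi_j$ for the three solutions in fact 3. They satisfy $M''+\frac32(M^2)'+M^3-M=zm$. Hence
$$M_1=-1+z(\partial^2-3\partial+2)^{-1}m+O(z^2),\qquad M_3=1+z(\partial^2+3\partial+2)^{-1}m+O(z^2),$$
$$M_2=-z(1+u)+z^2P_x+O(z^3).$$
By their growth rates, these solutions are biorthogonal to those at $-z$. Put $\tilde M_j(z)=M_{4-j}(-z)$. The projection onto the $j$-th solution has $(0,2)$ entry $1/G_j$, where
$$G_j=M_j'+\tilde M_j'+M_j^2-M_j\tilde M_j+\tilde M_j^2-1.$$
Substituting, and using $P_{xx}=P-\frac32u^2-3u$, we find
$$G_1=2-12z\big(v+\tfrac14\big)+O(z^2),\qquad G_2=-1+(2P+3)z^2+O(z^3).$$
We have $g=1/G_1$. The three projections add up to the identity, so $g(z)+g(-z)=-1/G_2$. This proves (5.1).

*Step 3: the profile equation.* Subtract from $F=1/z$ the same identity for $u=0$. By (5.1), the coefficient of $z$ gives $P=3(c+1)v$. Applying $4-\partial_x^2$, we obtain
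$$P+\tfrac12u^2=cu.\tag{5.2}$$
If $\sigma(u)=\varnothing$, this holds for every $c$, so $u=0$.

Otherwise $u\ne0$ and $c>3$. As long as $u<c$, equation (5.2) gives
$$u=c-\sqrt{c^2-2P},\qquad P''=(c-3)u-2u^2.$$
This is a planar system with a saddle at the origin, and $(P,P')\to0$ at $-\infty$. So the solution follows a branch of the unstable manifold, on which (1.3) holds. The negative branch is unbounded. The positive branch is $\phi_c$, which stays below $c$. ∎

## 6. Proof of Theorem 1.1

Let $E_1<E_2<\cdots$ be the eigenvalues of $u_0$, so that $c_j=c(E_j)$. The statements about the sequence $(c_j)$ follow from Proposition 2.4(a). Propositions 3.2, 4.5 and 5.1 give the following alternative.

> **(A)** Suppose $t_n\to\infty$, $x_n/t_n\to\xi$ and $u(x_n+\cdot,t_n)\to\tilde u$. Then either $\tilde u=0$, or for some $j$ we have $\xi=c_j$, $\sigma(\tilde u)=\{E_j\}$, and $\tilde u$ is a translate of $\phi_{c_j}$.

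### 6.1 The whole line

We first show that each soliton occurs exactly once. Fix $j$ and a sequence $t_n\to\infty$. Choose $E^-<E_j<E^+$ in $(0,z_*)$ with no other eigenvalue in $[E^-,E^+]$.

By Proposition 2.4(c), $[y^+(E^\pm)]$ is continuous on $\mathcal H$. So for small $\delta$, the functions $y_0^+(E^\pm)$ do not vanish at $\delta$-quiet points. We also take $\delta<\alpha(c_j)$.

Pass to a subsequence. By Lemma 2.2(a), the points at time $t_n$ that are not quiet lie within bounded distance of finitely many points $x_n^l$ whose mutual distances diverge. We may assume $u(x_n^l+\cdot,t_n)\to\tilde u^l$.

Simple zeros are stable. So for large $n$, the number of zeros of $y_0^+(E^\pm)$ for $u(t_n)$ is the sum of the corresponding numbers for the $\tilde u^l$. Lemma 3.1 gives
$$1=\#\big(\sigma(u_0)\cap(E^-,E^+)\big)=\sum_l\#\big(\sigma(\tilde u^l)\cap(E^-,E^+)\big).$$
By (A), exactly one $\tilde u^l$ is a translate of $\phi:=\phi_{c_j}$.

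The sequence $t_n$ was arbitrary. Hence there is $\tilde x(t)$ with $u(\tilde x(t)+\cdot,t)\to\phi$. Along any sequence of times tending to infinity, points with this property are unique up to $o(1)$.

Consider $G(b,t)=\int u(x+b,t)\phi'(x)\,dx$. We have $G(\tilde x(t),t)\to0$ and $G_b(\tilde x(t),t)\to\int\phi'^2$, and $G_{bb}$ is bounded. So for large $t$, $G(\cdot,t)$ has exactly one zero $x_j(t)$ in a fixed small neighbourhood of $\tilde x(t)$. Moreover $x_j-\tilde x\to0$.

The uniqueness of the soliton, the Lipschitz continuity of $u$ and the implicit function theorem show that $x_j$ is $C^1$ for large $t$. By (1.2) and (5.2),
$$x_j'=\frac{\int(\frac12u^2+P)(x+x_j,t)\,\phi''\,dx}{\int u(x+x_j,t)\,\phi''\,dx}\to c_j.$$

Now let $r=u-S_J$, and take any points $(x_n,t_n)$ with $t_n\to\infty$. Pass to a subsequence. If $x_n-x_j(t_n)$ is bounded for some $j\le J$, then $r(x_n,t_n)\to0$. Otherwise $S_J(x_n,t_n)\to0$, and the limit in (A) is zero or a soliton of index greater than $J$. Thus $\limsup\|r\|_{L^\infty}\le\alpha(c_{J+1})$. If $J<N$, evaluating at $x_{J+1}(t)$ gives the matching lower bound. This proves (1.4).

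### 6.2 The solitonic region

Put $h=(1-\partial_x^2)^{-1}(\frac12u^2+3v)$, so that $v_t=-h_x$. A direct computation gives $\mathfrak e_t+\mathfrak f_x=0$, where
$$\mathfrak e[u]=u(u-3v),\qquad\mathfrak f[u]=\tfrac23u^3+12v^2-3v_x^2+3(h_{xx}v-h_xv_x).$$
The quadratic form $\int\mathfrak e$ has Fourier symbol $(1+\mu^2)/(4+\mu^2)$. The quadratic part of $\int\mathfrak f$ has this symbol multiplied by $\omega'(\mu)\in[-\frac38,3]$.

Let $\varrho>0$ be a bounded weight with $|\varrho'|\le\varrho/R$, where $R$ is large. The kernels above decay exponentially. Commuting them with $\sqrt\varrho$ therefore costs a relative error $O(1/R)$. Estimating the cubic terms by Hölder's inequality, we get for all $f\in L^2\cap L^\infty$
$$\tfrac15\int\varrho f^2\le\int\varrho\,\mathfrak e[f]\le2\int\varrho f^2,\tag{6.1}$$
$$\max\Big\{\int\varrho\,(\mathfrak f-3\mathfrak e)[f],\ -\int\varrho\,(\mathfrak f+\tfrac38\mathfrak e)[f]\Big\}\le C\int\varrho\,(R^{-1}f^2+|f|^3).\tag{6.2}$$

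Let $\chi(x)=\frac2\pi\arctan e^x$, so that $0<\chi'\le\chi$ and $|\chi''|\le\chi'$. For $\gamma>0$ put
$$\varrho=\chi\Big(\frac{x-3t-\varepsilon T}{\gamma T}\Big).$$
The conservation law gives
$$\int\varrho\,\mathfrak e[u]\,dx\Big|_{t=0}^{t=T}=\int_0^T\!\!\int\varrho_x\,(\mathfrak f-3\mathfrak e)[u]\,dx\,dt.\tag{6.3}$$

For $j\le J$ we have $r(x_j(t)+\cdot,t)\to0$ locally uniformly. It follows that $\limsup\|r\|_{L^2}\le K$. It also follows that $\mathfrak e[u]$ and $\mathfrak f[u]$ differ by $o(1)$ in $L^1$ from the sums of the densities of $r$ and of the $J$ solitons.

For the $j$-th soliton, $\mathfrak f=c_j\mathfrak e$. Let $\mathcal E_j$ be its energy. As $T\to\infty$, it contributes $\mathcal E_j\,\chi((c_j-3-\varepsilon)/\gamma)$ to the term at $t=T$ in (6.3). It contributes the same amount minus $\mathcal E_j\,\chi(-\varepsilon/\gamma)$ to the right side. The term at $t=0$ tends to $\chi(-\varepsilon/\gamma)\,\mathcal E(u_0)$.

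Apply (6.1) to $r$ with the weight $\varrho$, and (6.2) with the weight $\varrho_x$. Using (1.4), we obtain
$$\limsup_{T\to\infty}\|r(T)\|^2_{L^2(x\ge(3+\varepsilon)T)}\le C_K\big(\chi(-\varepsilon/\gamma)+\gamma^{-1}\alpha(c_{J+1})\big).$$
The left side is the same for all $J$ with $c_{J+1}<3+\varepsilon$, because slower solitons leave the region. Let $J\to N$, and then $\gamma\to0$.

The half-line $x\le-(\frac38+\varepsilon)T$ is treated in the same way, with $\varrho=\chi\big((-x-\frac38t-\varepsilon T)/(\gamma T)\big)$. This proves (1.5). ∎

*Proof of Corollary 1.2.* By Lemma 2.1(a), convergence in $L^2$ within $X$ implies uniform convergence. So by fact 2, $D$ depends continuously on $u_0$, locally uniformly off $[z_*,\infty)$. Its zeros are real and simple. Hurwitz's theorem and Theorem 1.1 give the result. ∎

## 7. Proof of Theorem 1.3

Call a solution from Lemma 2.1 *rapid* if it is $C^\infty$ and $\int|x|^ku_0^2<\infty$ for all $k$. Write $O(t^{-\infty})$ for a quantity that is $O(t^{-k})$ for every $k$.

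### 7.1 Regions without solitons

**Lemma 7.1.** *Let $u$ be rapid and $\varepsilon>0$. Then $u=O(t^{-\infty})$ uniformly for $x\le-(\frac38+\varepsilon)t$, and for $x\ge C_Kt$ with $C_K$ large. There is $\varepsilon'>0$, depending only on $\varepsilon$, such that the same holds for $x\ge(3+\varepsilon)t$ if no soliton speed exceeds $3+\varepsilon'$.*

*Proof.* For the last claim, let
$$I(t)=\int\varrho\,\mathfrak e[u]\,dx,\qquad \varrho=\chi\Big(\frac{x-(3+\frac\varepsilon2)t-\frac\varepsilon2T}{R}\Big).$$
By (6.1) and (6.2),
$$I'\le\int\varrho_x\Big(\frac CR+C|u|-\frac{\varepsilon}{10}\Big)u^2\,dx.$$
Fix $R$ large and $\varepsilon'$ small. By (1.4) with $J=0$, we have $I'\le0$ for $t\ge t_0$, where $t_0$ is independent of $T$. For $t\le t_0$ we have $I'\le CI$. Thus $I(T)\le CI(0)=O(T^{-\infty})$. The Lipschitz bound turns this into a pointwise estimate.

For $x\ge C_Kt$, use a weight moving at speed $C_K/2$; no smallness is needed. On the left, use the reflected weight with $\frac38$ in place of $3$. Here $u\to0$ uniformly on $x\le0$, and on $x\ge0$ the weight is exponentially small in $T$. ∎

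### 7.2 A Bäcklund transformation

Call $(u,\psi,z)$ a *positive triple* if the following hold: $u$ is a $C^\infty$ solution as in Lemma 2.1; $0<|z|<z_*$; and $\psi>0$ solves (2.1), with both exponents in $(-1,1)$. Write $M=\psi_x/\psi$. A dot denotes $\partial_t+u\partial_x$.

**Lemma 7.2.** *For a positive triple we have $\sup_x|M|<1$. The formulas*
$$\hat x=x+\log\frac{1-M}{1+M},\qquad\hat u=\dot{\hat x},\qquad\hat\psi=\frac{\psi}{\psi^2-\psi_x^2}$$
*define a positive triple $(\hat u,\hat\psi,-z)$ in the variables $(\hat x,t)$, with $\hat M=-M$. The transformation is an involution and preserves rapidity. Both $\hat x-x$ and $\hat u$ are smooth functions of $(u,[y])$.*

*Proof.* Put $\rho=1-M^2$, $h=\psi_{xx}/\psi-1$, $\Gamma=h/z+u_x$ and $\mathcal J=\hat x_x$. From (2.1),
$$M_x=h+\rho,\qquad\rho\mathcal J=-2h-\rho,\qquad(\rho\mathcal J\psi^2)_x=-2zm\psi^2,\tag{7.1}$$
$$\dot\psi/\psi=\Gamma+1/z,\qquad\dot M=1+u-M\Gamma,\qquad(\rho\mathcal J)^{\displaystyle\cdot}=-2\Gamma\rho\mathcal J-2h^2/z.\tag{7.2}$$

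By reflection we may check positivity for $z>0$. Then $\psi$ decays at $+\infty$, so
$$\psi''-\psi=-z\int_x^\infty m\psi<0,\qquad\rho\mathcal J\psi^2=2z\int_x^\infty m\psi^2>0.$$
Thus $e^{-x}(\psi'+\psi)$ decreases to $0$, and $e^x(\psi'-\psi)$ decreases from $0$. This gives $|M|<1$ and $\mathcal J>0$. The limits of $M$ at $\pm\infty$ also lie in $(-1,1)$.

We have $\hat u=u-2\dot M/\rho$ and $\hat u_{\hat x}=u_x+\dot{\mathcal J}/\mathcal J$. Equations (7.1) and (7.2) give in turn
$$\hat M=-M,\qquad\hat h=h/\mathcal J,\qquad\hat\Gamma:=-\hat h/z+\hat u_{\hat x}=-\Gamma-\dot\rho/\rho.$$
Therefore $\dot{\hat\psi}/\hat\psi=\hat\Gamma-1/z$ and $\dot{\hat M}=1+\hat u-\hat M\hat\Gamma$. The first identity is the time equation at $-z$. Differentiating it in $\hat x$ and using the second gives $\hat h_{\hat x}+\hat M\hat h=-z\hat m$. This is the space equation at $-z$.

Compatibility of these two equations shows that $\hat u$ solves (1.1). The last identity in (7.1), applied to both triples, gives $\hat m=m/\mathcal J^3\ge0$. The involution property follows from $\hat M=-M$.

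Finally,
$$M=\frac{y_1}{y_0}-zu,\qquad\Gamma=\frac{y_2/y_0-1}{z}+\frac z2u^2+uM.$$
So $\hat x-x$ and $\hat u$ are smooth functions of $(u,[y])$, and $\hat u$ vanishes at $(0,[\mathbf e_j])$. At each end $[y]$ tends to some $[\mathbf e_j]$, locally uniformly in $t$. By (2.2) and the boundedness of $\mathcal J$, $\hat u$ is bounded in $L^2$ locally in time. It is therefore a solution as in Lemma 2.1. The same estimate shows that it is rapid when $u$ is. ∎

### 7.3 Induction on the number of solitons

Fix $\varepsilon$, and take $\varepsilon'$ from Lemma 7.1. We prove the following statement for all rapid solutions, by induction on the number of soliton speeds above $3+\varepsilon'$.

> **(B)** For each $\xi>3+\varepsilon$ there is $\Phi_\xi$, equal to zero or to a translate of $\phi_\xi$, such that $u=\Phi_\xi(x-\xi t)+O(t^{-\infty})$ uniformly in some cone $|x/t-\xi|\le\gamma$.

If there is no such speed, (B) follows from Lemma 7.1. Otherwise let $E=E_1$, and write $\lambda_j=\lambda_j(E)$.

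*Step 1: removing the fastest soliton.* By Lemma 3.1 and reflection, $\psi=y_0^-(\cdot,-E)$ may be taken positive. Its exponents are $-\lambda_1$ at $-\infty$ and $-\lambda_2$ at $+\infty$. Lemma 7.2 produces a rapid solution $\hat u$ and a positive solution $\hat\psi$ at $E$, with exponents $\lambda_1$ at $-\infty$ and $\lambda_2$ at $+\infty$. From now on $y^+$ and $y^0$ refer to $\hat u$ at $E$.

The slope $\hat w$ is finite, and $w^+<\hat w$ near $+\infty$. By (2.6), $w^+$ stays finite and below $\hat w$ on the whole line. By Lemma 3.1 and (2.7), $\hat u$ has no eigenvalue in $(0,E]$. The same then holds on its hull. There $w^+<w^0$ are finite and continuous, by (2.6), Lemma 3.1 and Proposition 2.4(c).

Normalize the joint solutions so that $\hat y=y^++y^0$. Each summand dominates at one end, so both have positive first component. Let $\Theta=\log(y_0^0/y_0^+)$. Its gradient is a continuous function on the hull, with value $(\lambda_2-\lambda_1)(1,-c_1)$ at $0$. Lemma 2.2(b) gives
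$$\Theta=(\lambda_2-\lambda_1)(\hat x-c_1t)+o(|\hat x|+t).\tag{7.3}$$

Let $c$ be a soliton speed of $\hat u$, so $c<c_1$. By Section 6.1 and (7.3), the pair $(\hat u,[\hat y])$ converges near the corresponding soliton to $(\phi_c,[y^+])$. So $u$ converges there, after recentring, to the transform of this pair.

This limit is not zero. Otherwise the transformed $\psi$ would be a positive free solution with equal exponents at both ends, hence a pure exponential. Transforming back would give $\phi_c=0$. By (A), $c$ is therefore a soliton speed of $u$. Thus $\hat u$ has fewer speeds above $3+\varepsilon'$ than $u$, and (B) holds for $\hat u$.

*Step 2: transferring the estimate.* Fix $\xi$, and let $\hat\Phi$ be the profile given by (B) for $\hat u$. It lies in the hull of $\hat u$. In a smaller cone, the lines $[y^+]$ and $[y^0]$ differ by $o(1)$ from those of $\hat\Phi(\hat x-\xi t)$, by continuity on the hull.

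For $\hat\Phi$, the three lines $[y^+],[y^0],[y^-]$ tend to $[\mathbf e_1],[\mathbf e_2],[\mathbf e_3]$ at both ends. The linearized equation for $[y]$ along each of them therefore has an exponential dichotomy. By (2.2), the differences are $O(t^{-\infty})$ in a still smaller cone.

If $\xi\ne c_1$, then by (7.3) $[\hat y]$ is exponentially close to $[y^+]$ or to $[y^0]$ in a small cone. If $\xi=c_1$, then $\hat\Phi=0$. In that case, integrating $\nabla\Theta$ within the cone gives
$$\Theta=(\lambda_2-\lambda_1)(\hat x-c_1t)+\mathrm{const}+O(t^{-\infty}).$$

In both cases $(\hat u,[\hat y])$ agrees, up to $O(t^{-\infty})$, with a positive triple that depends only on $\hat x-\xi t$. Transform back by Lemma 7.2 and use the Lipschitz bound on $u$. This gives $u=\Phi(x-\xi t)+O(t^{-\infty})$ in a cone, for some fixed $\Phi$. By (A), $\Phi$ is zero or a translate of $\phi_\xi$. This proves (B).

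*Conclusion.* Since $\varepsilon$ is arbitrary, (B) holds for every $\xi>3$. By Theorem 1.1, $\Phi_\xi\ne0$ exactly when $\xi$ is some $c_j$. Define $b_j$ by $\Phi_{c_j}=\phi_{c_j}(\cdot-b_j)$.

Cover $3+\varepsilon\le\xi\le C_K$ by finitely many of the cones in (B), each so narrow that it contains no $c_j$ except possibly its centre. In each cone the other solitons are exponentially small. Lemma 7.1 covers the rest of $\Omega_\varepsilon(t)$. ∎
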